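\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title{Cassels' problem with a logarithmic rate --- the exceptional set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pairs $(u,v)$ for which
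$q\dd{qu-\alpha}\dd{qv-\beta}\ll 1/\log q$ has infinitely many solutions for every choice of the shifts $\alpha,\beta$. We prove that the exceptions consist of the rational lines and a set of Hausdorff dimension strictly less than one. We also obtain this rate at almost every point of any analytic curve not contained in a rational line, and the rate $1/\log\log q$ for bases of real cubic fields. The proofs rest on a finitary entropy argument for the diagonal action on the space of grids.
\end{abstract}

\maketitle

\section{Introduction}

Write $\dd u$ for the distance from $u\in\R$ to $\Z$. Littlewood's conjecture predicts that $\liminf q\dd{qu}\dd{qv}=0$ for every pair $(u,v)$. Einsiedler, Katok and Lindenstrauss \cite{EKL} proved this outside a set of Hausdorff dimension zero. Our subject is the inhomogeneous property
\begin{equation}\label{eq:cassels}
\liminf_{|q|\to\infty}|q|\dd{qu-\alpha}\dd{qv-\beta}=0\quad\text{for all }\alpha,\beta\in\R .
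\end{equation}
Answering a question of Cassels, Shapira \cite{Sh} showed that \eqref{eq:cassels} holds for almost every pair, and also when $1,u,v$ is a basis of a totally real cubic field. He showed that it fails on the rational lines, that is, whenever $1,u,v$ are linearly dependent over $\Q$. Moshchevitin \cite{Mo} has recently found exceptions off these lines. Kim \cite{Kim} proved that the set of all exceptions has Hausdorff dimension one. His proof goes through measure rigidity and gives no rate.

Gorodnik and Vishe \cite{GV} showed that for almost every pair one can insert in \eqref{eq:cassels} a factor $(\log_{(5)}|q|)^\delta$, where $\log_{(5)}$ is the fifth iterate of the logarithm and $\delta>0$. Much better rates are known when $u$ and $\alpha$ are fixed in advance and only $\beta$ is arbitrary \cite{CZ,CT,HSSZ}. Chow and Technau \cite{CT} single out uniformity in both shifts as a difficulty that their method does not overcome.

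We work with a full factor of $\log q$ and both shifts arbitrary, and we bound the dimension of the exceptional set. Put
$$
\cC(u,v):=\sup_{\alpha,\beta\in\R}\ \liminf_{q\to+\infty}\ (\log q)\,q\dd{qu-\alpha}\dd{qv-\beta},
$$
and let $\cE$ be the set of pairs such that $\cC(u,v)=\infty$ and $1,u,v$ are linearly independent over $\Q$.

\begin{thm}\label{th:main}
The set $\cE$ has Hausdorff dimension strictly less than $1$. In particular, the set of all pairs with $\cC(u,v)=\infty$ has Hausdorff dimension exactly $1$.
\end{thm}

This strengthens the results for pairs of both \cite{GV} and \cite{Kim}. By \cite{Mo}, the set $\cE$ is not empty; we do not determine its dimension. Badziahin \cite{Bad} proved that $\liminf q\log q\log\log q\,\dd{qu}\dd{qv}>0$ on a set of dimension two. Hence the factor $\log q$ in Theorem \ref{th:main} cannot be replaced by $\log q\,(\log\log q)^{1+\ve}$.

Cassels' problem on manifolds is raised in \cite[\S6.4.2]{BRV}. For planar curves we need neither curvature nor a Diophantine hypothesis.

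\begin{thm}\label{th:curve}
For every Lipschitz function $f$ on an interval, the set of $u$ with $(u,f(u))\in\cE$ has Hausdorff dimension at most $1/2$.
\end{thm}

Thus $\cC$ is finite almost everywhere on any analytic curve not contained in a rational line. For example, for \emph{every} irrational $v$ we have $\cC(u,v)<\infty$ for almost every $u$.

Recall that $(u,v)$ is \emph{very well multiplicatively approximable} (VWMA) if $\liminf q^{1+\ve}\dd{qu}\dd{qv}=0$ for some $\ve>0$. These pairs form a null set for Lebesgue measure and for a wide class of fractal measures \cite{KLW}. They account for nearly all exceptions.

\begin{thm}\label{th:zero}
For every $\ve>0$ there exists $C$ such that the pairs which are not VWMA and satisfy $\cC(u,v)>C$ form a set of packing dimension at most $\ve$. In particular, the pairs in $\cE$ which are not VWMA form a set of packing dimension zero.
\end{thm}

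The method also applies to explicit pairs, such as $(\sqrt[3]2,\sqrt[3]4)$.

\begin{thm}\label{th:cubic}
If $1,u,v$ is a basis of a real cubic field, then
$$
\sup_{\alpha,\beta\in\R}\ \liminf_{q\to+\infty}\ (\log\log q)\,q\dd{qu-\alpha}\dd{qv-\beta}<\infty .
$$
\end{thm}

There is a parallel statement for grids, that is, translates of lattices. Put $N(z):=z_1z_2z_3$.

\begin{thm}\label{th:lattice}
There exists $C$ such that, for almost every unimodular lattice in $\R^3$, each of its translates contains a sequence $z\to\infty$ with $0<N(z)<C/\log\|z\|$.
\end{thm}

Section 2 fixes notation and gives the dynamical reformulation. Section 3 shows that a random linear perturbation of any grid contains a point with small product, with exponentially high probability. Section 4 deduces that lattices which stay low in the cusp and have a badly approximable translate carry almost no entropy. That section is a finitary counterpart of the high entropy method \cite{EK}, of the analysis of exceptional returns in \cite{EKL}, and of the comparison of base and fibre entropy in \cite{EL}. Its only deep input is Bourgain's projection theorem. Section 5 proves the theorems. To control the cusp there, we follow Kim \cite{Kim} in using height functions of Benoist--Quint type \cite{BQ} along the two edges of the expanding cone.

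\section{Preliminaries}

\subsection{Space of grids}
Let $G_0:=\SL(3,\R)$. Let $G$ be the group of affine maps with linear part in $G_0$, written as $4\times4$ matrices with bottom row $(0,0,0,1)$. We write $\vol$ for Haar measure, $|\cdot|$ for Lebesgue measure, and $\|\cdot\|$ for the maximum norm. Let $X$ be the space of unimodular lattices in $\R^3$, let $Y$ be the space of their translates, and let $\pi:Y\to X$ be the projection. The \emph{height} of $x\in X$ is
$$
\hgt(x):=\max\{\|\lambda\|^{-1}:\lambda\in x\setminus\{0\}\}\ge1,
$$
and $\hgt(y):=\hgt(\pi(y))$ for $y\in Y$.

We use the following standard facts, in which $H=\hgt(x)$. The lattice $x$ has a basis of vectors of norm $O(H^2)$. The dual lattice $x^*$ has height $O(H^2)$ and contains the cross product of any two vectors of $x$. For $K\ge2$, the stabiliser of $x$, or of a translate of $x$, has $(KH)^{O(1)}$ elements of norm at most $K$. By Siegel's formula, the lattices of height at least $K$ have measure $O(K^{-3})$.

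\subsection{Dynamical reformulation}
Let $\fa:=\{t\in\R^3:t_1+t_2+t_3=0\}$ and $a_t:=\diag(e^{t_1},e^{t_2},e^{t_3})$. For $\tau,p\in\R^2$ and $s\in\R$, put $a(\tau):=a_{(-\tau_1-\tau_2,\tau_1,\tau_2)}$ and
$$
n(p)z:=(z_1,z_2+p_1z_1,z_3+p_2z_1),\qquad u_{32}(s)z:=(z_1,z_2,z_3+sz_2).
$$
Then
\begin{equation}\label{eq:conj}
a(\tau)n(p)a(\tau)^{-1}=n(e^{2\tau_1+\tau_2}p_1,\,e^{\tau_1+2\tau_2}p_2).
\end{equation}
To the pair $p=(u,v)$ we attach the lattice $x_p:=n(p)\Z^3$. Define
\begin{align*}
\cW(L,\ve)&:=\{y\in Y:\ \exists z\in y\cap(e^{-L},e^L)^3\text{ with }N(z)<\ve\},\\
\cN(R,T)&:=\{x\in X:\ \pi^{-1}(x)\not\subset\cW(RT,R/T)\},\\
\cB(R,T)&:=\{x\in\cN(R,T):\ \hgt(a_tx)\le e^{T/R}\text{ whenever }\|t\|\le RT\}.
\end{align*}
The last two sets shrink as $R$ grows.

\begin{lem}\label{l:dyn}
If $a(\tau)x_p\notin\cN(R,T)$, then for all $\alpha,\beta$ there is an integer $q\ge1$ with
$$
|\log q-\tau_1-\tau_2|<RT\quad\text{and}\quad q\dd{qu-\alpha}\dd{qv-\beta}<R/T .
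$$
\end{lem}

\begin{proof}
The grid $a(\tau)(x_p-(0,\alpha,\beta))$ lies in $\cW(RT,R/T)$, and $a(\tau)$ preserves $N$.
\end{proof}

\subsection{Boxes in root coordinates}
We treat $X$ and $Y$ together. Consider real arrays $c=(c_{ij})$ with $1\le i\le3$, where $j\le3$ for $X$ and $j\le4$ for $Y$. For $t\in\fa$, let $[t]$ be the array $(t_i-t_j)$, with $t_4:=0$. We call $c$ \emph{admissible} if
$$
c_{ii}=0,\qquad c_{ik}\le c_{ij}+c_{jk},\qquad c\ge[t]\ \text{ for some }t\in\fa .
$$
Admissible arrays form a rational polyhedral cone, which is stable under the entrywise maximum $c\vee c'$. We write $\Sigma c$ for the sum of the entries, and $\one$ for the $3\times3$ array whose off-diagonal entries equal $1$.

For admissible $c$ and $K\ge2$, define subsets of $G_0$, or of $G$, by
$$
B_c(K):=\{g:|g_{ij}|\le Ke^{-c_{ij}}\},\qquad V_c:=\{g:|g_{ij}-\delta_{ij}|<e^{-c_{ij}}/100\}.
$$
By admissibility, products and inverses of elements of $B_c(K)$ lie in $B_c(K^{O(1)})$, and $V_c^{-1}V_c\subset B_c(2)$. Also $a_t^{-1}B_c(K)a_t=B_{c+[t]}(K)$. The Haar measure of a subset of $G_0$ is proportional to the Lebesgue measure of the cone joining it to $0$. Hence
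$$
\vol V_c\gg e^{-\Sigma c},\qquad \vol B_c(K)\le K^{O(1)}e^{-\Sigma c}.
$$
Choose a maximal set of points $z_k$ of $X$, or of $Y$, for which the sets $V_cz_k$ are disjoint. The sets $B_c(2)z_k$ then cover the space. We fix a Borel partition $\cP_c$ whose $k$-th atom is contained in $B_c(2)z_k$.

\begin{lem}\label{l:box}
Let $c,c'$ be admissible and $K\ge2$.
\begin{enumerate}
\item[(a)] Any set $B_c(K)z$ meets at most $K^{O(1)}\exp\Sigma(c\vee c'-c)$ atoms of $\cP_{c'}$.
\item[(b)] The set $\{z:\hgt(a_tz)\le K\}$ meets $K^{O(1)}$ atoms of $\cP_{[t]}$.
\item[(c)] If $c,c'\ge[t]$ and $\hgt(a_tz)\le K$, then $B_c(K)z\cap B_{c'}(K)z$ meets $K^{O(1)}$ atoms of $\cP_{c\vee c'}$.
\item[(d)] If $c\ge0$, $\hgt(z)\le K$ and $P\in\cP_c$, then $\{g:\|g\|\le K,\ gz\in P\}$ is covered by $K^{O(1)}$ right translates of $B_c(O(1))$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose first that $c'\ge c$. If the $k$-th atom of $\cP_{c'}$ meets $B_c(K)z$, then $z_k=g_kz$ with $g_k\in B_c(K^{O(1)})$. The sets $V_{c'}g_k$ are disjoint, and we compare volumes. In general, apply this to $c\vee c'$, and note that each atom of $\cP_{c\vee c'}$ lies in a set $B_{c'}(2)z'$.

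(b) The set lies in $B_{[t]}(K^{O(1)})a_{-t}\Z^3$.

(c) A point of the intersection has the form $gz=g'z$ with $g\in B_c(K)$ and $g'\in B_{c'}(K)$. The element $g^{-1}g'\in B_{[t]}(K^{O(1)})$ fixes $z$, so it takes $K^{O(1)}$ values. If $g_1^{-1}g_1'=g^{-1}g'$, then $g_1g^{-1}=g_1'g'^{-1}\in B_{c\vee c'}(K^{O(1)})$. Now use (a).

(d) Fix $g_0$ in the set. Any other element lies in $B_c(O(1))g_0\gamma$, where $\gamma$ fixes $z$ and has norm $K^{O(1)}$.
\end{proof}

\subsection{Exponents}
Let $T$ tend to infinity along a sequence, and for each $T$ let a probability measure $\nu_T$ and a countable partition be given. We say that $\nu_T$ has \emph{exponent} $h$ if at most $e^{(h+o(1))T}$ atoms have positive measure, and each has measure at most $e^{-(h-o(1))T}$. The Shannon entropy is then $(h+o(1))T$. Conditioning on sets of measure $e^{-o(T)}$ does not change the exponent.

\begin{lem}\label{l:reg}
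Let countably many sequences of partitions be given, each with $e^{O(T)}$ atoms of positive measure. After passing to a subsequence and conditioning on sets of measure $e^{-o(T)}$, all their exponents exist.
\end{lem}

\begin{proof}
For one sequence, discard the atoms whose measure is less than half the average. Sort the others by measure into $O(T)$ dyadic classes, keep the heaviest class, and pass to a subsequence. Repeat this for each sequence in turn and diagonalise.
\end{proof}

\section{Quantitative recurrence estimates}

In this section $L$ is a large integer, and $M$ is the largest power of $2$ not exceeding $L^{1/200}$. We prove the following large deviation bound.

\begin{prop}\label{p:rec}
There exists $\delta_0>0$ such that for every compact $\Omega\subset G_0$, all large $L$, and every $y\in Y$ with $\hgt(y)\le e^{\delta_0L}$,
$$
\vol\{g\in\Omega:gy\notin\cW(2L,1/L)\}\le e^{-\delta_0L}.
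$$
\end{prop}

We first show that a random $n(p)$ disposes of a definite proportion of any prescribed set of parameters $s$ in $u_{32}(s)$. The variance estimate is modelled on C\'ordoba's argument \cite{Co}.

\begin{lem}\label{l:trial}
Let $\hgt(y)\le M$, and let $W\subset[0,1]$ satisfy $|W|\ge1/M$. For all $p\in[0,1]^2$ outside a set of measure $1/M$, there is $W_p\subset W$ with $|W_p|\gg|W|(\log L)^2/L$ such that
$$
u_{32}(s')n(p')y\in\cW(2\log L,1/L)
$$
whenever $\|p'-p\|\le L^{-2}$ and $|s'-s|\le L^{-2}$ for some $s\in W_p$.
\end{lem}

\begin{proof}
The \emph{centre} of a point $z\in y$ with $z_1>0$ is $\zeta:=-(z_2,z_3)/z_1$. Divide $D:=[-4,4)^2$ into squares of side $\sigma:=M^{-6}$. Let $Q$ range over the powers of $2$ in $[M^{10},M^{11}]$.

\emph{Step 1: choice of centres.} Fix one of the squares, and let $S$ be the concentric square of side $\sigma/2$. The convex region $\{Q\le z_1<2Q,\ \zeta\in S\}$ has inradius $\gg M^4$, while $\pi(y)$ has a fundamental domain of diameter $O(M^2)$. So the region contains $(\frac7{12}+o(1))\sigma^2Q^3$ points of $y$.

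Call a line \emph{radial} if it contains two of these points and passes within $M^{-14}$ of the origin. Parallel radial lines coincide. Indeed, let $\lambda$ be a difference of two of our points on the first line, and let $\lambda'\in\pi(y)$ join the two lines. Then $\lambda\times\lambda'$ is a dual vector of norm $O(M^{-3})$, so it vanishes.

On each radial line, let $z$ be our point with least first coordinate, and discard all the other points $z'$. The lattice vector $z'-z$ determines the line, and hence $z'$. It lies within $O(1)$ of the pyramid $\{0<z_1\le Q,\ \zeta\in S\}$. So at most $(\frac1{12}+o(1))\sigma^2Q^3$ points are discarded. The remaining points have $M^{-38}$-separated centres, because two points with closer centres span a line at distance $O(\|z\times z'\|/\|z-z'\|)=O(M^{-15})$ from the origin.

Taking the values of $Q$ in increasing order, select in each square exactly $\sigma^2Q^3/8$ of these centres, at distance at least $M^{-39}$ from those selected earlier. This is possible because each earlier centre excludes at most one candidate. Let $Z_Q\subset D$ be the set selected for $Q$. Altogether we have $O(M^{33})$ centres, and they are $M^{-39}$-separated.

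\emph{Step 2: parallelograms.} Let $\delta$ range over the powers of $2$ in $[1/M,1]$. Put $w:=(100LQ^3\delta)^{-1}$ and
$$
P_s=P_s(Q,\delta):=\{r\in\R^2:\ \delta\le r_1<2\delta,\ w\le r_2+sr_1\le2w\}.
$$
If $\zeta\in Z_Q$ is the centre of $z$ and $r=p-\zeta\in P_s$, then
$$
u_{32}(s)n(p)z=z_1\cdot(1,\,r_1,\,r_2+sr_1)
$$
has positive coordinates with product at most $0.32/L$. Moving $p$ and $s$ by $L^{-2}$ changes each coordinate by a factor $1+o(1)$, and the coordinates stay in $(L^{-2},L^2)$. We may therefore take for $W_p$ the set of $s\in W$ such that $p\in\zeta+P_s(Q,\delta)$ for some $Q$, $\delta$ and $\zeta\in Z_Q$.

For fixed $s$, two of these parallelograms can meet only if they have different centres $\zeta,\zeta'$ with $|\zeta_2-\zeta_2'+s(\zeta_1-\zeta_1')|\le2/L$. This confines $s$ to an interval of length $O(M^{39}/L)$. Removing all these intervals, of total length $O(M^{105}/L)$, leaves a set $W'\subset W$ with $|W'|\ge|W|/2$.

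\emph{Step 3: variance.} Fix $Q$ and $\delta$. Let $\mu$ be $8Q^{-3}$ times counting measure on $Z_Q$, minus Lebesgue measure on $D$. It vanishes on each square, so $\mu(C)=O(\sigma)$ for every convex set $C$. With $k_s:=(\delta w)^{-1}1_{P_s}$, we have for $p\in[0,1]^2$
$$
\mu*k_s(p)=800L\cdot\#\{\zeta\in Z_Q:p\in\zeta+P_s\}-1 .
$$
The function $r\mapsto(\delta w)^{-2}|(r+P_s)\cap P_{s'}|$ is at most $\delta^{-2}\min(L^2,|s-s'|^{-1})$. Its superlevel sets are convex, by the Brunn--Minkowski inequality. Hence
$$
\Big|\int_{\R^2}(\mu*k_s)(\mu*k_{s'})\Big|\ll\sigma\delta^{-2}\min(L^2,|s-s'|^{-1}),
$$
and so $\|\int_{W'}\mu*k_s\,ds\|_2^2\ll M^{-4}\log L$. By Chebyshev's inequality,
$$
\int_{W'}\#\{\zeta\in Z_Q:p\in\zeta+P_s\}\,ds\ge\frac{|W'|}{1600L}
$$
for all $p$ outside a set of measure $O(M^{-2}\log L)$. There are $\asymp(\log L)^2$ pairs $(Q,\delta)$. We sum over them and use that the parallelograms are disjoint for $s\in W'$.
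\end{proof}

For $y\in Y$, let $W(y)$ be the set of $s\in[0,1]$ which lie within $L^{-2}$ of some $s'\in[0,1]$ with $u_{32}(s')y\notin\cW(L,1/L)$. We now iterate Lemma \ref{l:trial} along a diagonal flow commuting with $u_{32}$.

\begin{lem}\label{l:wall}
There exists $\delta_1\in(0,1)$ such that, if $\hgt(y)\le e^{L/100}$, then $|W(n(p)y)|\le L^{-\delta_1}$ for all $p\in[0,1]^2$ outside a set of measure $e^{-\delta_1L}$.
\end{lem}

\begin{proof}
Let $p$ be uniformly distributed, and let $b:=\diag(1/4,2,2)$, so that $bn(p)b^{-1}=n(8p)$. We first show that
\begin{equation}\label{eq:nondiv}
\mathbb E\,\hgt(b^kn(p)x)\ll1\qquad\text{if }2^k\ge2H^3,\text{ where }H=\hgt(x).
\end{equation}
Let $K\ge1$, and suppose that $\|b^kn(p)\lambda\|\le1/K$ with $0\ne\lambda\in x$. Then $\|\lambda\|\le2|\lambda_1|\le2\cdot4^k$, and $p$ lies in a set of measure $O((2^kK\|\lambda\|)^{-2})$. A ball of radius $\varrho\ge1/H$ contains $O((\varrho H)^3)$ points of $x$, and $O(\varrho^3)$ points if $\varrho\ge H^2$. So the sum of $\|\lambda\|^{-2}$ over these $\lambda$ is $O(H^5+4^k)=O(4^k)$. Thus the height exceeds $K$ with probability $O(K^{-2})$, which gives \eqref{eq:nondiv}.

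Define stopping times $k_j$ as follows, starting from $k_0=0$. Let $S_j$ be the square of the grid of mesh $8^{-k_j}$ which contains $p$, and let $p^{(j)}$ be its lower left corner. Put
$$
y_j:=b^{k_j}n(p^{(j)})y,\qquad H_j:=\hgt(y_j),\qquad k_{j+1}:=k_j+\lceil3\log_2(LH_j)\rceil .
$$
Given $S_j$, we have $b^{k_j}n(p)y=n(p')y_j$ with $p'$ uniform in $[0,1]^2$. By \eqref{eq:nondiv}, $\mathbb E(H_{j+1}\mid S_j)\le C$ for an absolute constant $C$.

Let $J:=\lfloor L/(100\log L)\rfloor$. Outside an event of probability $(CM^{-1/4})^J$ we have $H_1\cdots H_J\le M^{J/4}$. In that case $H_j\le M$ for at least $3J/4$ indices $j\in[1,J]$, and $4^{k_j}\le e^{L/2}$ for all $j\le J$.

The sets $W_j:=\bigcup_{\tilde p\in S_j}W(n(\tilde p)y)$ decrease with $j$ and contain $W(n(p)y)$. Call $j$ \emph{active} if $H_j\le M$, $4^{k_j}\le e^{L/2}$ and $|W_j|\ge1/M$. For active $j$, apply Lemma \ref{l:trial} to $y_j$ and $W_j$. The matrix $b$ commutes with $u_{32}(s)$, and
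$$
b^{-k_j}\cW(2\log L,1/L)\subset\cW(L,1/L),\qquad 8^{k_j-k_{j+1}}\le L^{-2}.
$$
So the subset of $W_j$ provided by the lemma is disjoint from $W_{j+1}$. Hence, with conditional probability at least $1-1/M$,
\begin{equation}\label{eq:gain}
|W_{j+1}|\le\big(1-\delta_2(\log L)^2/L\big)|W_j|,
\end{equation}
where $\delta_2>0$ is absolute. The probability that \eqref{eq:gain} fails for $J/4$ or more active indices is at most $2^JM^{-J/4}$.

Both exceptional probabilities are exponentially small in $L$. Outside these events, either some $|W_j|<1/M$, or \eqref{eq:gain} holds at least $J/2$ times. In the second case $|W_{J+1}|\le L^{-\delta_2/300}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rec}]
Here implied constants may depend on $\Omega$. Call a grid $y'$ \emph{good} if $|W(y')|\le L^{-\delta_1}$. Put $d:=\diag(L^{-2/3},L^{-2/3},L^{4/3})$ and $J:=\lfloor L/(2\log L)\rfloor$. For $0\le j\le J$,
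$$
d^ju_{32}(s)d^{-j}=u_{32}(L^{2j}s),\qquad d^{-j}\cW(L,1/L)\subset\cW(2L,1/L).
$$

Let $\Omega':=n([-1,1]^2)\Omega$. Since $d^{-j}n(p)d^j=n(p_1,L^{-2j}p_2)$, the invariance of Haar measure and Lemma \ref{l:wall} give
\begin{align*}
\vol\{g\in\Omega:d^jgy\text{ is not good}\}
&\le\int_{\Omega'}\big|\{p\in[0,1]^2:n(p)d^jgy\text{ is not good}\}\big|\,dg\\
&\ll e^{-\delta_1L}+\vol\{g\in\Omega':\hgt(d^jgy)>e^{L/100}\}.
\end{align*}
The fibres of the map $g\mapsto g\pi(y)$ on $\Omega'$ have $\ll\hgt(y)^{O(1)}$ elements. So the last volume is $\ll\hgt(y)^{O(1)}e^{-3L/100}$, which is exponentially small if $\delta_0$ is small.

It remains to bound the set $\Omega_0$ of $g\in\Omega$ such that $gy\notin\cW(2L,1/L)$ and $d^jgy$ is good for all $j\le J$. For $g\in G_0$, let $S_g:=\{s\in[0,1):u_{32}(s)g\in\Omega_0\}$. Take an interval of length $L^{-2j}$ which meets $S_g$, and divide it into $L^2$ equal parts. Choose $s\in S_g$ in the leftmost part meeting $S_g$. Every other part meeting $S_g$ lies in $s+L^{-2j}W(d^ju_{32}(s)gy)$. So at most $1+L^{2-\delta_1}$ parts meet $S_g$. By induction $|S_g|\le(2L^{-\delta_1})^J$, which is exponentially small in $L$. Finally, $\vol\Omega_0=\int|S_g|\,dg$, and the integrand vanishes outside a fixed compact set.
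\end{proof}

\section{Lattices with a badly approximable translate}

All our theorems will be deduced from the following covering estimate.

\begin{prop}\label{p:cover}
For every $\ve>0$ there exists $R=R(\ve)\ge1$ such that for all $T\ge R$ and $x\in X$, the set
$$
\{g\in G_0:\ \|g\|\le2,\ gx\in\cB(R,T)\}
$$
is covered by $e^{\ve T}$ right translates of $B_{T\one}(O(1))$. In particular, the set of $p\in[0,1]^2$ with $n(p)x\in\cB(R,T)$ is covered by $O(e^{\ve T})$ squares of side $e^{-T}$.
\end{prop}

A \emph{family} is a sequence of finitely supported probability measures $\nu_T$ on $\cB(R_T,T)$, where $T\to\infty$ and $R_T\to\infty$. It has \emph{profile} $h$ if, for every admissible $c$, it has exponent $h(c)$ with respect to $\cP_{Tc}$. By Lemma \ref{l:box}(a), it is enough that the exponents exist for rational $c$. So by Lemmas \ref{l:box}(a),(b) and \ref{l:reg}, every family can be refined to one with a profile. We shall prove that all profiles vanish.

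By Lemma \ref{l:box}(a),(b),
\begin{equation}\label{eq:lip}
h([t])=0,\qquad 0\le h(c')-h(c)\le\Sigma(c'-c)\quad\text{if }c\le c'.
\end{equation}
By Lemma \ref{l:box}(a),(c) and the submodularity of Shannon entropy,
\begin{equation}\label{eq:sub}
h(c\vee c')+h(c'')\le h(c)+h(c')\quad\text{if }c''\le c\text{ and }c''\le c'.
\end{equation}

Given $t\in\fa$ and $\kappa,R'>0$, we have $a_{Tt}\cB(R,T)\subset\cB(R',\kappa T)$ for all large $R$. Hence the \emph{magnification}
$$
h^{t,\kappa}(c):=\kappa^{-1}h([t]+\kappa c)
$$
of a profile is a profile. By a diagonal argument, so is a pointwise limit of profiles. By \eqref{eq:lip}, every sequence of profiles has a convergent subsequence. The class of profiles is also invariant under permutations of the indices.

\begin{lem}\label{l:linear}
If there is a non-zero profile, then there is a non-zero profile of the form $h(c)=\sum_{i\ne j}D_{ij}c_{ij}$ with $0\le D_{ij}\le1$.
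\end{lem}

\begin{proof}
Let $h$ be a profile and $\{i,j,k\}=\{1,2,3\}$. Let $e$ be the array with a single entry $1$, in position $(i,j)$, and let $D$ be the essential supremum of $\partial_eh$. Choose an interior point $c$ of the cone with $\partial_eh(c)>D-\ve$. Choose $t\in\fa$ with $t_i-t_j=c_{ij}$ and with $t_k-t_j$ slightly less than $c_{kj}$. The triangle inequalities for $c$ are strict, so the five off-diagonal entries of $[t]$ other than $(i,j)$ are smaller than those of $c$.

Let $c'$ and $c'+re$ be admissible, with $r>0$. For small $\kappa$, apply \eqref{eq:sub} to $[t]+\kappa(c'+re)$ and $c+\kappa c'_{ij}e$, both of which dominate $[t]+\kappa c'$. This gives
$$
h^{t,\kappa}(c'+re)-h^{t,\kappa}(c')\ge\frac{h(c+\kappa(c'_{ij}+r)e)-h(c+\kappa c'_{ij}e)}{\kappa}.
$$
The right side tends to $r\,\partial_eh(c)$ as $\kappa\to0$, and the left side is at most $rD$. Letting $\kappa\to0$ and then $\ve\to0$ along subsequences, we obtain a profile with $\partial_eh\equiv D$.

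This operation preserves any partial derivative which is already constant. We perform it for the six positions in turn, beginning with one for which $D>0$.
\end{proof}

The next three lemmas exclude all non-zero linear profiles.

\begin{lem}\label{l:low}
The function $D(c_{12}+c_{21})$ with $D>0$ is not a profile.
\end{lem}

\begin{proof}
Suppose that it is. Let $c_{12}=c_{21}=0$, let the other off-diagonal entries of $c$ equal $100$, and let $c':=c+[(1,-1,0)]$. Then $h(c)=h(c')=0$ and $h(c\vee c')=2D$. So some atom of $\cP_{Tc}$ meets some atom of $\cP_{Tc'}$ in a set of measure $e^{-o(T)}$. Fix a lattice $x$ of the support in this set. Every point of the set is $gx=g'x$ with $g\in B_{Tc}(O(1))$ and $g'\in B_{Tc'}(O(1))$.

As in the proof of Lemma \ref{l:box}(c), the points with a given value of $\gamma=g^{-1}g'$ lie in $O(1)$ atoms of $\cP_{T(c\vee c')}$. Hence the stabiliser of $x$ contains at least $e^{DT}$ elements $\gamma$ with
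\begin{equation}\label{eq:gamma}
\|\gamma\|\ll e^{2T},\qquad|\gamma_{31}|,|\gamma_{32}|\ll e^{-98T}.
\end{equation}

Suppose that a matrix $Z$ maps $x$ into itself, has norm at most $e^{7T}$, and has third row of norm at most $e^{-30T}$. We claim that $Z=0$. Otherwise, applying $Z$ to a basis of $x$ of norm $e^{o(T)}$ gives a non-zero $\lambda\in x$ with $\|\lambda\|\le e^{8T}$ and $|\lambda_3|\le e^{-29T}$. Then $\hgt(a_{T(-10,-10,20)}x)\ge e^{2T}$, contrary to $x\in\cB(R_T,T)$.

The claim applies to $\gamma\gamma'-\gamma'\gamma$, so the elements \eqref{eq:gamma} commute. Next, let $P\in\Z[\mathsf X]$ be a monic divisor of the characteristic polynomial $\chi$ of $\gamma$. Then $\|P(\gamma)\|\ll e^{6T}$, and the third row of $P(\gamma)$ is $(0,0,P(\gamma_{33}))+O(e^{-94T})$. Taking $P=\chi$ gives $\chi(\gamma_{33})\ll e^{-94T}$. So some irreducible factor $P$ satisfies $P(\gamma_{33})\ll e^{-31T}$, and the claim gives $P(\gamma)=0$. Thus $\chi$ is a power of $P$, and $\gamma$ is either the identity or generates a cubic field.

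A cubic field is its own centraliser in $\operatorname{Mat}(3,\Q)$. So all the elements \eqref{eq:gamma} are units of one cubic field, and their logarithmic embeddings have norm $O(T)$. A unit cube contains $O(1)$ of them, uniformly in the field, since there are only finitely many algebraic integers of degree at most $3$ with bounded conjugates. Their number is therefore $O(T^3)$, a contradiction.
\end{proof}

We shall use Bourgain's projection theorem \cite{Bo}, in the form of \cite[Theorem~1]{He}. Here $N_\delta$ denotes the covering number at scale $\delta$.

\begin{thm}[Bourgain]\label{th:bourgain}
Given $0<d<2$ and $\kappa>0$, there exists $\ve>0$ such that the following holds for small $\delta$. Let $E$ be a subset of the unit disc with $N_\delta(E)\ge\delta^{-d+\ve}$, and let $\mu$ be a probability measure on the set of directions. Suppose that for all $\varrho\ge\delta$, all discs $B$ and all arcs $I$ of radius $\varrho$,
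$$
N_\delta(E\cap B)\le\delta^{-\ve}\varrho^\kappa N_\delta(E),\qquad\mu(I)\le\delta^{-\ve}\varrho^\kappa .
$$
Then for all directions outside a set of $\mu$-measure $\delta^\ve$, the orthogonal projection of every $E_1\subset E$ with $N_\delta(E_1)\ge\delta^\ve N_\delta(E)$ has covering number at least $\delta^{-d/2-\ve}$.
\end{thm}

\begin{lem}\label{l:high}
If a linear profile has $D_{12},D_{23}>0$, then either $D_{13}>D_{12}$ or $D_{13}=D_{12}=1$.
\end{lem}

\begin{proof}
Put $\delta:=e^{-T}$ and $d:=D_{12}+D_{13}$, and assume that $d<2$. For $r\in[0,1]^3$ with $r_3\le r_1+r_2$, let $c(r)$ be the admissible array with $(c_{12},c_{23},c_{13})=r$ and $c_{21}=c_{32}=c_{31}=1$.

Each atom of $\cP_{Tc(r)}$ meets $O(1)$ atoms of $\cP_{Tc(0)}$. So by Markov's inequality we can choose $P\in\cP_{Tc(0)}$ with $\nu_T(P)=\delta^{h(c(0))+o(1)}$ such that, for $r=(1,0,1)$, $(0,1,0)$ and $(0,1,1)$, the support of $\nu_T|_P$ meets at most $\delta^{h(c(0))-h(c(r))-o(1)}$ atoms of $\cP_{Tc(r)}$.

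Fix $x$ in this support. By Gaussian elimination, each point of $P$ can be written as $lUx$. Here $l$ is bounded and lower triangular with off-diagonal entries $O(\delta)$, and $U$ is bounded and upper unipotent. Thus $l\in B_{Tc(r)}(O(1))$ for every $r$. Choose one such expression for each point, and put $\xi:=(U_{12},U_{23},U_{13})$. The corresponding entries of $U'U^{-1}$ are
$$
\xi_1'-\xi_1,\qquad\xi_2'-\xi_2,\qquad\xi_3'-\xi_3-(\xi_1'-\xi_1)\xi_2 .
$$
Round $\xi$ to $\delta\Z^3$, and regard it as a random variable under $\nu_T$ conditioned on $P$. Lemma \ref{l:box}(a) bounds probabilities and Lemma \ref{l:box}(d) bounds numbers of values. Using the arrays $c(r_1,0,r_1)$, $c(0,r_2,0)$, $c(1,1,1)$ and $c(0,1,1)$ in turn, we find:
\begin{enumerate}
\item[(i)] $(\xi_1,\xi_3)$ takes at most $\delta^{-d-o(1)}$ values, and lies in any ball of radius $\varrho\ge\delta$ with probability at most $\delta^{-o(1)}\varrho^d$;
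\item[(ii)] the same holds for $\xi_2$, with $D_{23}$ in place of $d$;
\item[(iii)] each value of $\xi$ has probability at most $\delta^{d+D_{23}-o(1)}$;
\item[(iv)] $(\xi_2,\xi_3-\xi_1\xi_2)$ is confined to $\delta^{-D_{23}-D_{13}-o(1)}$ squares of side $\delta$.
\end{enumerate}
The bounds are uniform in $\varrho$ by monotonicity.

Let $E$ and $E'$ be the sets of values of $(\xi_1,\xi_3)$ and of $\xi_2$ whose probability is at least a quarter of the average. The event $E\times E'$ has probability at least $1/2$. By (iii), it contains at least $\delta^{-d-D_{23}+o(1)}$ values of $\xi$. Hence $\#E=\delta^{-d+o(1)}$ and $\#E'=\delta^{-D_{23}+o(1)}$, and the uniform measures on $E$ and $E'$ also satisfy (i) and (ii). Moreover, a proportion $\delta^{o(1)}$ of the $\xi_2\in E'$ each occur together with a proportion $\delta^{o(1)}$ of $E$.

Up to a bounded factor, $(\xi_1,\xi_3)\mapsto\xi_3-\xi_1\xi_2$ is an orthogonal projection whose direction is a bi-Lipschitz function of $\xi_2$. Theorem \ref{th:bourgain} and (iv) now give $D_{23}+D_{13}\ge D_{23}+d/2+\ve$. Hence $D_{13}>D_{12}$.
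\end{proof}

The last case is where the shift enters. It may depend on the lattice in an arbitrary way, and we must find a scale at which it can be frozen at little cost.

\begin{lem}\label{l:full}
The function $\Sigma c$ is not a profile.
\end{lem}

\begin{proof}
Suppose that it is. Above each lattice of the support choose a grid outside $\cW(R_TT,R_T/T)$, and lift $\nu_T$ to $Y$ accordingly. Write arrays for $Y$ as $(c,f)$, where $f=(c_{14},c_{24},c_{34})$. By Lemma \ref{l:reg}, we may assume that the lifted measures have exponents $\hat h(c,f)$. These satisfy \eqref{eq:lip} and \eqref{eq:sub}. The function
$$
\bar h(c,f):=\hat h(c,f)-\Sigma c
$$
is the limit of $T^{-1}$ times the conditional entropy of $\cP_{T(c,f)}$ given $\pi^{-1}\cP_{Tc}$. Hence for admissible arrays $k,k'$ we have
\begin{align}
\bar h(k\vee k')&\le\bar h(k)+\bar h(k')&&\text{if }k,k'\ge[t]\text{ for some }t,\label{eq:r1}\\
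\bar h(k\vee k')+\bar h(k\wedge k')&\le\bar h(k)+\bar h(k')&&\text{if }k\wedge k'\text{ is admissible},\label{eq:r2}
\end{align}
where $\wedge$ is the entrywise minimum. The first inequality follows from Lemma \ref{l:box}(a),(c), and the second from \eqref{eq:sub} and the linearity of $\Sigma c$.

For compact $S\subset\fa$, let $[S]$ be the entrywise maximum of $[t]$ over $t\in S$. Consider the triangles $\Delta=\{t\in\fa:t_i\le f_i\}$ of \emph{size} $\Sigma f>0$. Let $\rho$ be the supremum of $\bar h([\Delta])/\Sigma f$; by \eqref{eq:lip}, $\rho\le1$. Put $\ve:=\delta_0/200$. After a magnification we may assume that the triangle with $f=(1,1,1)$, for which $[\Delta]=(3\cdot\one,f)$, satisfies
$$
\bar h([\Delta])\ge3\rho-3\ve .
$$

Let $S_j$ be the side $t_j=1$ of $\Delta$. Place along it $m$ triangles of size $3/m$, consecutive ones sharing a vertex. By \eqref{eq:r1}, the value of $\bar h$ on the array of their union is at most $3\rho$. Letting $m\to\infty$ gives $\bar h([S_j])\le3\rho$. The array $[S_j]$ is obtained from $[\Delta]$ by replacing the $j$-th column by zero. Two applications of \eqref{eq:r2} therefore give $\bar h(0,f)\le3\rho+6\ve$. Hence
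$$
\hat h(3\cdot\one,f)-\hat h(0,f)\ge18-9\ve .
$$

It follows that some atom of $\cP_{T(0,f)}$ contains $e^{(18-10\ve)T}$ grids $y_k$ of the support which lie in distinct atoms of $\cP_{T(3\cdot\one,f)}$. Let $y$ be one of them, and write $y_k=g_ky+w_k$ with $g_k\in G_0$, $\|g_k\|\ll1$ and $\|w_k\|\ll e^{-T}$. Put $V:=V_{3T\one}\subset G_0$. If $Vg_k$ meets $Vg_l$, then $y_k\in B_{T(3\cdot\one,f)}(O(1))y_l$. So the sets $Vg_k$ have bounded overlap, and their union has volume $\gg e^{-10\ve T}$.

Since $\hgt(y)=e^{o(T)}$, Proposition \ref{p:rec} applies with $L=\lfloor T/10\rfloor$. It gives $k$ and $g\in V$ with $gg_ky\in\cW(2L,1/L)$. The map $z\mapsto g^{-1}z+w_k$ sends this grid to $y_k$, and it changes each coordinate of a point of $(e^{-2L},e^{2L})^3$ by a factor between $1/2$ and $2$. So $y_k\in\cW(T,100/T)$, contrary to the choice of the grids.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cover}]
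Suppose that there is a non-zero profile, and take a linear one by Lemma \ref{l:linear}. The identity $h([t])=0$ says that $\sum_jD_{ij}=\sum_jD_{ji}$ for each $i$. So the directed graph with edges $\{(i,j):D_{ij}>0\}$ is a union of cycles. By Lemma \ref{l:low} it is not a single $2$-cycle, so it is strongly connected. Lemma \ref{l:high} then shows that all $D_{ij}$ are positive. Applied to the orderings $(i,j,k)$ and $(i,k,j)$, it shows that they all equal $1$. This contradicts Lemma \ref{l:full}.

Hence all profiles vanish. It follows that for $R$ large and $T\ge R$, the set $\cB(R,T)$ meets at most $e^{\ve T/2}$ atoms of $\cP_{T\one}$. Otherwise, uniform measures on representatives of these atoms would yield a profile with $h(\one)\ge\ve/2$. If the set in the proposition is not empty, then $\hgt(x)\ll e^{T/R}$. Lemma \ref{l:box}(d) completes the proof, after enlarging $R$.
\end{proof}

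\section{Proof of the main theorems}

\subsection{Orbits which stay low}
We begin with the three theorems for which the height condition in $\cB(R,T)$ is easy to check.

\begin{proof}[Proof of Theorem \ref{th:zero}]
Let $R=R(\ve/2)$ and $\tau_k:=(1+\frac1{3R})^k$, and put $T_k:=\tau_k/R=3(\tau_{k+1}-\tau_k)$. Suppose that $p=(u,v)$ is not VWMA and that $\cC(p)>3R^2$. By Lemma \ref{l:dyn}, $a(\tau_k,\tau_k)x_p\in\cN(R,T_k)$ for all large $k$.

Let $\tau\in[0,2\tau_k]^2$. A non-zero vector of norm less than $1$ in $a(\tau)x_p$ comes from a vector of $x_p$ with first coordinate $0<|q|\le e^{4\tau_k}$. The cube of its norm is at least $|q|\dd{qu}\dd{qv}\ge e^{-o(\tau_k)}$. Hence
$$
a(\tau_k,\tau_k)x_p\in\cB(R,T_k)\quad\text{for all }k\ge k_0,
$$
for some $k_0$. Fix $k_0$ and consider all $p$ with this property. By \eqref{eq:conj} and Proposition \ref{p:cover}, those in a square of side $e^{-3\tau_k}$ are covered by $O(e^{\ve T_k/2})$ squares of side $e^{-3\tau_{k+1}}$, once $k$ is large. So those in a unit square form a set of upper box dimension at most $\ve$. Take the union over $k_0$ and over the unit squares.
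\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lattice}]
Let $R=R(1)$ and let $T$ run over the integers. The height condition in $\cB(R,T)$ fails on a set of measure $O(T^2e^{-3T/R})$. By Proposition \ref{p:cover}, the part of $\cB(R,T)$ in a fixed compact set has measure $O(e^{-5T})$. By the Borel--Cantelli lemma, almost every lattice lies outside $\cN(R,T)$ for all large $T$. Each of its translates then contains points with $\|z\|<e^{RT}$ and $0<N(z)<R/T$. These points tend to infinity, and we take $C=R^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cubic}]
Here implied constants depend on $p=(u,v)$. Put $b_\tau:=a(\tau,\tau)$. Each unit of the multiplier ring of $\Z+\Z u+\Z v$ acts by an integer matrix whose eigenvectors are $(1,-u,-v)$ and its two conjugates. The matrix $n(p)$ maps the first eigenvector to $(1,0,0)$. So there is a unipotent matrix $w$, differing from the identity only in the first row, such that $wn(p)$ maps the other two eigenvectors to $(0,u-u',v-v')$ and $(0,u-u'',v-v'')$.

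Let $k_\sigma$ be the one-parameter subgroup of the lower right $\SL(2,\R)$ with these eigenvectors. Its eigenvalues are $e^{\pm\sigma}$ if the field is totally real, and $e^{\pm i\sigma}$ otherwise. No eigenvector lies on an axis, so both off-diagonal entries of its generator are non-zero.

Put $x_0:=wx_p$. By Dirichlet's unit theorem, the pairs $(\tau,\sigma)$ for which $b_\tau k_{-\sigma}$ represents the square of a unit form a lattice $\Pi\subset\R^2$. For these pairs $b_\tau x_0=k_\sigma x_0$. In particular, the orbit $\{b_\tau x_0:\tau\in\R\}$ is bounded.

The coordinate $\sigma$ is injective on $\Pi$, since a unit with two equal conjugates is rational. Up to a factor $i$, its values are logarithms of algebraic numbers. Baker's theorem \cite[Theorem~3.1]{Ba} therefore gives $\kappa$ such that $|\sigma|\gg\|(\tau,\sigma)\|^{-\kappa}$ on $\Pi\setminus\{0\}$. We combine this with the box principle, as in \cite{GV}. For every large $m$, there is an element of $\Pi$ with $|\tau|\ll m$ and $m^{-\kappa}\ll|\sigma|\ll m^{-1}$. Adding its multiples to an element near $(3S/2,0)$, we find $\theta>0$ with the following property: for large $S$, the values of $\sigma$ on $\Pi\cap\{S\le\tau\le2S\}$ are $S^{-\theta}$-dense in $[0,1]$.

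Let $R=R(1/2)$ and $T:=\theta\log S/(10R)$. Fix a short interval $I=[0,\sigma_0]$. By Proposition \ref{p:cover}, the set of $\sigma\in I$ with $k_\sigma x_0\in\cB(R,T)$ has measure $O(e^{-T/2})$.

If $k_\sigma x_0$ violates the height condition, then $|N(k_\sigma\lambda)|\le e^{-3T/R}$ for some non-zero $\lambda=(\lambda_1,\lambda')\in x_0$ with $\|\lambda\|\ll e^{RT}$. Since the orbit of $x_0$ under $b_\tau$ is bounded, $|\lambda_1|\|\lambda'\|^2\gg1$, and $x_0$ has $O(AB^2)$ non-zero points with $|\lambda_1|\le A$ and $\|\lambda'\|\le B$. The direction of $k_\sigma\lambda'$ crosses the axes with speed $\gg1$. So a given $\lambda$ accounts for a set of $\sigma$ of measure $O(e^{-3T/R}|\lambda_1|^{-1}\|\lambda'\|^{-2})$. Summing over the $O(T^2)$ dyadic ranges of $(|\lambda_1|,\|\lambda'\|)$ gives a total of $o(1)$.

Hence $k_{\sigma^*}x_0\notin\cN(R,T)$ for some $\sigma^*\in I$. Choose $(\tau,\sigma)\in\Pi$ with $S\le\tau\le2S$ and $|\sigma-\sigma^*|\le e^{-10RT}$. Then $b_\tau x_p=gk_{\sigma^*}x_0$, where $g=b_\tau w^{-1}b_{-\tau}k_{\sigma-\sigma^*}$ is within $O(e^{-10RT})$ of the identity. It follows that $b_\tau x_p\notin\cN(2R,T)$. For any shifts, Lemma \ref{l:dyn} now gives $q$ with $\log q\asymp S$ and product $O(1/\log S)$.
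\end{proof}

\subsection{Excursions into the cusp}
We turn to Theorems \ref{th:main} and \ref{th:curve}. Let $E(C,q_0)$ be the set of pairs for which some shifts satisfy $(\log q)q\dd{qu-\alpha}\dd{qv-\beta}\ge C$ for all $q\ge q_0$. It is closed, and $\{\cC=\infty\}=\bigcap_C\bigcup_{q_0}E(C,q_0)$. So $\cE$ is a Borel set.

By Frostman's lemma, it suffices to bound $s$ for a compactly supported probability measure $\mu$ on $\cE$ which gives mass $O(\varrho^s)$ to balls of radius $\varrho$. We may assume that $s\ge1/2$. After restricting $\mu$, we may also assume that for each $C$ it is supported on some $E(C,q_0)$.

We first choose the scales. For an integer $T$, consider the condition
\begin{equation}\label{eq:D}
|m_0-m_1u-m_2v|\ge e^{-20T}\quad\text{for all }m\in\Z^3\setminus\{0\}\text{ with }|m_1|,|m_2|\le e^T.
\end{equation}
Suppose that it fails at $p\in\cE$ for all large $T$. By linear independence, the offending vectors for $T$ and $T+1$ are non-proportional infinitely often. Their cross product then gives a rational point with denominator $O(e^{2T})$ within $O(e^{-19T})$ of $p$. For a given $T$, the set of such $p$ has $\mu$-measure $O(e^{6T-19T/2})$. So $\mu$-almost every $p$ satisfies \eqref{eq:D} infinitely often. By the Borel--Cantelli lemma, there is a sequence of $T$ for which \eqref{eq:D} holds on a set of measure at least $T^{-2}$. We keep only these $T$ and $p$.

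Put $\Lambda_p(\tau):=a(T\tau)x_p$ and
$$
\phi_p(\tau):=T^{-1}\log\max\big(\hgt\Lambda_p(\tau),\,\hgt\Lambda_p(\tau)^*\big).
$$
This function is $2$-Lipschitz, and $\phi_p(\tau)\le\tau_1+\tau_2$ for $\tau_1,\tau_2\ge0$. The vectors of $\Lambda_p(\tau)^*$ are
$$
\big(e^{(\tau_1+\tau_2)T}(m_0-m_1u-m_2v),\ e^{-\tau_1T}m_1,\ e^{-\tau_2T}m_2\big),\qquad m\in\Z^3 .
$$
If $\Lambda_{\tilde p}(\tau)=n(w)\Lambda_p(\tau)$, then a vector $\lambda$ of $\Lambda_p(\tau)$, or of its dual, is carried to
\begin{equation}\label{eq:move}
\tilde\lambda=(\lambda_1,\lambda_2+w_1\lambda_1,\lambda_3+w_2\lambda_1)\quad\text{or}\quad\tilde\lambda=(\lambda_1-w_1\lambda_2-w_2\lambda_3,\lambda_2,\lambda_3),
\end{equation}
respectively.

Next fix rational $\theta,\sigma\in(0,1)$. By \emph{time} $r\ge100$ we mean the point $\tau=((r-\theta)/2,\theta)$. Call a non-zero vector $\lambda$ of $\Lambda_p(\tau)$, or of its dual, \emph{flat} if $|\lambda_3|\le e^{-\sigma T}$. Flatness is preserved as $r$ varies. Put $|\lambda|':=\max(|\lambda_1|,|\lambda_2|)$ and
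$$
\Psi_p(r):=\max\Big(\sigma,\ \max_{\lambda\text{ flat}}\big(-T^{-1}\log|\lambda|'\big)\Big).
$$
This function is $\frac12$-Lipschitz, and $\phi_p(\tau)\le\Psi_p(r)$. A flat vector of $\Lambda_p(\tau)$ has $|\lambda|'\ge e^{-(\tau_1+\theta)T}$. By \eqref{eq:D},
\begin{equation}\label{eq:flat}
|\lambda|'\ge e^{-(\tau_1-1)T}\quad\text{for flat }\lambda\in\Lambda_p(\tau)^* .
\end{equation}
In particular, $\Psi_p(100)\le51$.

We now use the Arzel\`a--Ascoli theorem, the pigeonhole principle and Lemma \ref{l:reg}. Along a subsequence, they give sets $E_T$ of measure $e^{-o(T)}$ with the following two properties.
\begin{itemize}
\item The functions $\phi_p$ and $\Psi_p$ converge to limits $\phi$ and $\Psi$, locally uniformly and uniformly in $p\in E_T$. This holds for all $\theta,\sigma$, and also with the roles of $u$ and $v$ exchanged.
\item For all $r,r'\ge0$, the measure $\mu$ conditioned on $E_T$ has an exponent $F(r,r')$ with respect to the partition into rectangles of size $e^{-rT}\times e^{-r'T}$. We call these \emph{$(r,r')$-rectangles}.
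\end{itemize}
The function $F$ is non-decreasing and $1$-Lipschitz in each variable, with $F(0,0)=0$ and $F(r,r)\ge sr$. By the submodularity of entropy, its increments in one variable are non-increasing in the other.

For $\rho\in\{\frac34,1\}$, let $\cA_\rho$ be the set of $r>0$ such that $\partial_1F(r,r')$ exists and is positive for all rational $r'\in(0,\rho r)$. Put $A_\rho(r):=|\cA_\rho\cap[0,r]|$, and define $A_\rho^*$ in the same way with the variables exchanged. For almost every $r\notin\cA_\rho$, we have $\partial_1F(r,r')=0$ for all $r'\ge\rho r$. Integrating along a segment from the origin, we obtain
\begin{equation}\label{eq:FA}
F(r,r')\le A_\rho(r)+A_\rho^*(r')\quad\text{if }\rho\le r'/r\le1/\rho .
\end{equation}

The first lemma says that $F$ grows slowly where the orbit is low.

\begin{lem}\label{l:A}
Let $\ve,\kappa>0$, $R=R(\ve)$ and $\tau_1,\tau_2\ge R\kappa$. Suppose that $\phi<\kappa/R$ on the closed ball of radius $R\kappa$ about $\tau$. Then, with $(r,r')=(2\tau_1+\tau_2,\tau_1+2\tau_2)$,
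$$
F(r+\kappa,r')-F(r,r')\le\ve\kappa .
$$
\end{lem}

\begin{proof}
The measure $\mu$ is supported on sets $E(C,q_0)$ with $C$ arbitrarily large. So by Lemma \ref{l:dyn}, $\Lambda_p(\tau)\in\cN(R,\kappa T)$ for all $p\in E_T$ once $T$ is large. By hypothesis these lattices lie in $\cB(R,\kappa T)$. Now use \eqref{eq:conj} to apply Proposition \ref{p:cover} in each $(r,r')$-rectangle.
\end{proof}

The second says that, inside the cusp, $F$ can grow only while the orbit descends.

\begin{lem}\label{l:B}
Let $r\in\cA_\rho$, $r\ge100$ and $\Psi(r)>\sigma$. If $\rho=\frac34$, assume also that $\Psi(r)\le r/5$. Then $\Psi(r+\kappa)=\Psi(r)-\kappa/2$ for all small $\kappa>0$.
\end{lem}

\begin{proof}
Put $\psi:=\Psi(r)$ and $\psi_0:=\min(\psi,\tau_1-1)$. The hypotheses give $\tau_1+2\theta+\psi_0<\rho r$. Let $\kappa<\min(\sigma,\psi-\sigma)$ be so small that there is a rational $r'$ with
$$
\tau_1+2\theta+\psi_0+\kappa<r'<\rho r .
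$$
Suppose that $\Psi(r+\kappa)=\psi-\kappa/2+\kappa'$ with $0<\kappa'\le\kappa$.

For $p\in E_T$, let $\lambda(p)$ be a primitive flat vector at time $r$ whose image at time $r+\kappa$ attains $\Psi_p(r+\kappa)$. Between these times, one of its first two coordinates is expanded by $e^{\kappa T/2}$ and the other is contracted by the same factor. At time $r$ the expanded coordinate is at most $e^{-(\psi+\kappa'-o(1))T}$ in absolute value. The contracted coordinate is at most $e^{-(\psi-\kappa+\kappa'-o(1))T}$, and by the definition of $\Psi_p(r)$ it is at least $e^{-(\psi+o(1))T}$. Keeping half of $E_T$, we may assume that the vectors $\lambda(p)$ all belong to the lattices, or all belong to the duals.

Let $p$ and $\tilde p$ lie in the same $(r,r')$-rectangle. At time $r$ their lattices differ by $n(w)$, where $|w_1|\le1$ and $|w_2|\le e^{-(\psi_0+\kappa)T}$. Let $\tilde\lambda$ be the image \eqref{eq:move} of $\lambda=\lambda(p)$. In the dual case, the lower bound just obtained and \eqref{eq:flat} give $|w_2\lambda_3|\le e^{-(\kappa-o(1))T}|\lambda_2|$. In both cases, therefore, $|\tilde\lambda|'\le e^{-(\psi-\kappa)T}$ and $|\tilde\lambda_3|\le2e^{-\sigma T}$.

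If $\tilde\lambda\times\lambda(\tilde p)$ were non-zero, it would be a flat vector with $|\cdot|'\ll e^{-(\psi-\kappa+\sigma)T}$. This is impossible because $\kappa<\sigma$. So $\tilde\lambda=\pm\lambda(\tilde p)$. Comparing the expanded coordinates in \eqref{eq:move} gives $|w_1|\le e^{-(\kappa'-o(1))T}$. Hence $F(r+\kappa',r')=F(r,r')$, contrary to $r\in\cA_\rho$.
\end{proof}

\begin{lem}\label{l:C}
Let $100\le r_0\le r_1$. If $\rho=1$, assume that $r_0=100$. If $\rho=\frac34$, assume that $\Psi(r)\le r/5$ on $[r_0,r_1]$ for all $\theta,\sigma$. Then for all $\theta,\sigma$ and all $r\in[r_0,r_1]$,
$$
A_\rho(r)+\Psi(r)\le r/2+2r_0+1 .
$$
\end{lem}

\begin{proof}
Put $\Phi(r):=A_\rho(r)-r/2$. By Lemma \ref{l:B}, $\Phi+\Psi$ is non-increasing on every subinterval of $[r_0,r_1]$ on which $\Psi>\sigma$. Also $(\Phi+\Psi)(r_0)\le2r_0$. Passing to the left end of a maximal such interval, we obtain
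\begin{equation}\label{eq:sun}
\Phi(r)+\Psi(r)\le\max\Big(2r_0,\ \sigma+\max_{[r_0,r]}\Phi\Big).
\end{equation}
So it suffices to show that $\Phi\le2r_0$ on $[r_0,r_1]$.

Suppose not, and let $Z$ be the set of $r\le r_1$ with $\Phi(r)=\max_{[r_0,r]}\Phi>2r_0$. Its image under the Lipschitz function $\Phi$ contains an interval, so $|Z|>0$. Almost everywhere on $Z$ we have $\Phi'\ge0$, so almost every point of $Z$ lies in $\cA_\rho$. By \eqref{eq:sun}, $\Psi=\sigma$ on $Z$ for all $\theta,\sigma$. Hence $\phi((r-\theta)/2,\theta)=0$ for all $r\in Z$ and all $\theta\in[0,1]$.

Let $r\in\cA_\rho$ be a density point of $Z$, and let $\tau=((r-\frac12)/2,\frac12)$. For fixed $R$, we have $\phi=o(\kappa)$ on the ball of radius $R\kappa$ about $\tau$, as $\kappa\to0$. By Lemma \ref{l:A}, the function $F(\cdot,\tau_1+1)$ has right derivative zero at $r$. Since $\tau_1+1<\rho r$, this contradicts $r\in\cA_\rho$.
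\end{proof}

\begin{proof}[Proof of Theorem \ref{th:curve}]
If $\mu$ is supported on the graph of $f$, then $F(r+\kappa,r+\kappa)=F(r+\kappa,r)$ for $\kappa\ge0$. So the derivative of $F(r,r)$ is at most $1_{\cA_1}(r)$ almost everywhere. By Lemma \ref{l:C},
$$
sr\le F(r,r)\le A_1(r)\le r/2+O(1)
$$
for all $r$. Hence $s\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that $s\ge1-\eta$. We shall reach a contradiction when $\eta$ is a small absolute constant. The implied constants below are absolute, and in particular independent of $\eta$.

For $r\le1/\eta$ we have $F(r,r)\ge r-1$. By \eqref{eq:FA} and Lemma \ref{l:C}, applied in both variables, $F(r,r)+\Psi(r)\le r+O(1)$. So $\Psi=O(1)$ on $[100,1/\eta]$. Lemma \ref{l:C} therefore applies with $\rho=\frac34$ and $r_0=O(1)$, again in both variables. By \eqref{eq:FA}, $F(r,r')\le(r+r')/2+O(1)$ whenever $r,r'\le1/\eta$ and $\frac34\le r'/r\le\frac43$. Submodularity gives $F(r,r')+F(r',r)\ge F(r,r)+F(r',r')$. Hence in the same region
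\begin{equation}\label{eq:half}
F(r,r')=(r+r')/2+O(1).
\end{equation}

We claim that $\phi<K$, for a large absolute constant $K$, on the sector
$$
\mathcal S:=\{\tau:\ 0<\tau_1,\tau_2\le1/(3\eta),\ \tfrac23\le\tau_2/\tau_1\le\tfrac32\}.
$$
If not, let $\tau\in\mathcal S$ be the first point with $\phi(\tau)=K$ on some ray from the origin. Put $(r,r')=(2\tau_1+\tau_2,\tau_1+2\tau_2)$. Then $r,r'\ge K$ and $\frac78\le r'/r\le\frac87$.

For $p\in E_T$, let $\lambda(p)$ attain $\phi_p(\tau)$. Since $\phi<K$ earlier on the ray, one of the coordinates of $\lambda(p)$ which are contracted along the ray has size $e^{-(K+o(1))T}$. This is the first coordinate for a lattice vector, and the second or third for a dual vector. Keeping a third of $E_T$ and passing to a subsequence, we may assume that the same case always occurs. By symmetry we may exclude the third coordinate.

Let $p$ and $\tilde p$ lie in the same $(r-K/10,r')$-rectangle. Their lattices at $\tau$ differ by $n(w)$, where $|w_1|\le e^{KT/10}$ and $|w_2|\le1$. Let $\tilde\lambda$ be the image \eqref{eq:move} of $\lambda(p)$. The vector $\tilde\lambda\times\lambda(\tilde p)$ has norm at most $e^{-(1.9K-o(1))T}$, so it vanishes. Thus $\tilde\lambda=\pm\lambda(\tilde p)$ has norm $e^{-(K+o(1))T}$, and \eqref{eq:move} gives $|w_1|\le e^{o(T)}$. So $F(r,r')=F(r-K/10,r')$. For large $K$ this contradicts \eqref{eq:half}, and the claim is proved.

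Finally, let $R=R(1/4)$, and let $\kappa>KR$ be a large absolute constant. If $\eta$ is small, the ball of radius $R\kappa$ about $\tau=(\frac1{4\eta},\frac1{4\eta})$ lies in $\mathcal S$. With $r=\frac3{4\eta}$, Lemma \ref{l:A} and \eqref{eq:half} give
$$
\kappa/2-O(1)\le F(r+\kappa,r)-F(r,r)\le\kappa/4,
$$
which is false. Hence $\cE$ has Hausdorff dimension at most $1-\eta$. By \cite{Sh}, $\cC=\infty$ on every rational line, and this gives the second assertion.
\end{proof}

\end{document}
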